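# A modular Klyachko theorem and the structure of the Lie module

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klyachko's theorem says that the Lie module $\mathrm{Lie}(n)$ is induced from a cyclic group when $n$ is invertible. We prove a version valid in every characteristic: if $n=p^dk$ with $p\nmid k$, then over $\mathbb Z_{(p)}$ the module $\mathrm{Lie}(n)$ is induced from an explicit module for $\mathrm{AGL}_d(p)\times S_k$. We parametrise all non-projective indecomposable summands of $\mathrm{Lie}(n)$, with their vertices and sources, and prove two conjectures of Bryant, Lim and Tan. We identify the primitives of the Selick–Wu functor $\mathcal A^{\min}$. We also decompose all Lie powers of free modules for all finite $p$-groups.

## 1. Introduction

Let $\mathrm{Lie}(n)$ be the multilinear part of the free Lie algebra on $n$ generators. It is an $S_n$-module of rank $(n-1)!$, and it determines the $n$th Lie power $L^n(V)$ of every vector space $V$. Throughout, $F$ is a perfect field of characteristic $p$, and
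$$n=p^dk,\qquad p\nmid k .$$
Write $\mathrm{Lie}_F(n)=\mathrm{Lie}^{\max}(n)\oplus \mathrm{Lie}^{\rm pf}(n)$, where the first summand is projective and the second has no non-zero projective summand.

### Previous results

In characteristic zero, or when $d=0$, the Lie module is induced from a faithful linear character of the cyclic group $C_n$, given enough roots of unity [Kl]. For $d>0$ the best results known to us are the following.

* **Summands.** Erdmann and Schocker [ES] parametrised the non-projective summands for $d=1$. Erdmann and Tan [ET] used this to compute the dimension of the projective-free part of the restriction to a Sylow subgroup. The complexity of $\mathrm{Lie}(n)$ is $d$ [ELT, CHN]. Using [BSc], Bryant, Danz, Erdmann and Müller [BDEM] reduced the study of vertices and sources to $n=p^d$, and treated $n=8,9$ by computer. They asked whether $\mathrm{Lie}^{\rm pf}(p^d)$ is always indecomposable, whether it is an endo-$p$-permutation module, and what its vertices and sources are.
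* **Growth.** Bryant, Lim and Tan [BLT] proved that $\dim\mathrm{Lie}^{\max}(n)/(n-1)!\to1$ along integers that are not powers of $p$, and proved an analogue for Lie powers. They conjectured that both results hold without this restriction.
* **Loop spaces.** Selick and Wu [SW] reduced natural decompositions of loop suspensions to natural coalgebra decompositions of the tensor algebra $T(V)$. They showed that the smallest natural retract $\mathcal A^{\min}(V)$ containing $V$ has primitives only in degrees $p^d$. These primitives were not identified in general; see [LLW, §1].
* **Lie powers of free modules.** Among $p$-groups, the decomposition was known in all degrees for cyclic and generalised quaternion groups [BSt, BM]. For the Klein four group, Kovács and Stöhr [KS] reached degree 8, and found to their surprise that no new indecomposables appear there.

### New results

Let $E=\mathbb F_p^d$, $\mathrm{GL}_d=\mathrm{GL}(E)$ and $\mathrm{AGL}_d=E\rtimes \mathrm{GL}_d$. We use two classical integral representations of $\mathrm{AGL}_d$.

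* The *Steinberg module* $\mathrm{St}_d$ is the top reduced homology of the poset of non-zero proper linear subspaces of $E$. It has rank $p^{d(d-1)/2}$ and is projective over $\mathbb Z_{(p)}\mathrm{GL}_d$.
* The module $A_d=A(E)$ is the top reduced homology of the poset of non-empty proper affine subspaces of $E$ (see [Lu]). It has rank $a_d=\prod_{i=1}^d(p^i-1)$.

Both are trivial for $d=0$. We use the same symbols after a change of coefficients. Embed $\mathrm{AGL}_d\times S_k$ in $S_n$ by its action on $E\times\{1,\dots,k\}$.

**Theorem A.** *Over $\mathbb Z_{(p)}$, and hence over every field of characteristic $p$,*
$$\mathrm{Lie}(n)\;\cong\;\operatorname{Ind}_{\mathrm{AGL}_d\times S_k}^{S_n}\big((\mathrm{St}_d\otimes A_d)\boxtimes \mathrm{Lie}(k)\big).$$
*In particular, $\mathrm{Lie}(p^d)\cong\operatorname{Ind}_{\mathrm{AGL}_d}^{S_{p^d}}(\mathrm{St}_d\otimes A_d)$.*

For $r\le d$, let $E_r\le S_n$ be a semiregular elementary abelian subgroup of order $p^r$. It is unique up to conjugacy. For a $p$-regular partition $\lambda$ of $m$, let $P^\lambda$ be the corresponding indecomposable projective $FS_m$-module, and let $\ell_\lambda$ be its multiplicity in $\mathrm{Lie}^{\max}(m)$. For an $S_m$-module $P$, put
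$$\mathrm{Lie}(j)\circ P=\operatorname{Ind}_{S_m\wr S_j}^{S_{mj}}(P^{\otimes j}\otimes\mathrm{Lie}(j)).$$

**Theorem B.** *The module $\mathrm{Lie}(p^r)\circ P^\lambda$ has exactly one indecomposable summand $M(r,\lambda)$ whose vertex has order $p^r$. This summand has vertex $E_r$ and source $A_r$. The $M(r,\lambda)$ are pairwise non-isomorphic, and*
$$\mathrm{Lie}_F(n)\cong\bigoplus_{r=0}^d\ \bigoplus_{\lambda\vdash n/p^r}M(r,\lambda)^{\oplus\ell_\lambda},$$
*where $\lambda$ runs over $p$-regular partitions. Moreover, $\mathrm{Lie}_F(n)$ is an endo-$p$-permutation module, and $M(d,(1))$ is the Green correspondent of $\mathrm{St}_d\otimes A_d$.*

**Theorem C.** *Both conjectures of [BLT] hold, with exponentially small error.*

1. *There is $c=c(p)<1$ such that $\dim\mathrm{Lie}^{\max}(n)=(1-O(c^n))\,(n-1)!$.*
2. *Let $2\le\dim V<\infty$. There are $c=c(p,\dim V)<1$ and natural direct summands $B^n(V)$ of both $L^n(V)$ and $V^{\otimes n}$ such that $\dim B^n(V)=(1-O(c^n))\dim L^n(V)$.*

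For a natural coalgebra retract $\mathcal A$ of $T$, let $\operatorname{Prim}_n\mathcal A$ be the multilinear part of its primitives of degree $n$.

**Theorem D.** *Let $F=\mathbb F_p$, and let $c_\lambda$ be the multiplicity of $P^\lambda$ as a summand of $\operatorname{Prim}_{|\lambda|}\mathcal A$. Then*
$$\operatorname{Prim}_n\mathcal A\cong\bigoplus_{r=0}^d\ \bigoplus_{\lambda\vdash n/p^r}M(r,\lambda)^{\oplus c_\lambda}.$$
*For the minimal retract, $\operatorname{Prim}_{p^d}\mathcal A^{\min}$ is indecomposable: it is the Green correspondent of $\mathrm{St}_d\otimes A_d$.*

**Theorem E.** *Let $F$ be algebraically closed, $G$ a finite group, and $V$ a projective $FG$-module of finite dimension $v$.*

1. *Every indecomposable summand of $L^n(V)$ has an elementary abelian vertex $Q$ and source $A(Q)$. Only finitely many isomorphism classes occur as $n$ and $V$ vary.*
2. *If $G$ is a $p$-group, then*
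$$L^n(V)\cong\bigoplus_Q(\operatorname{Ind}_Q^GA(Q))^{\oplus b_Q},\qquad b_Q=\frac{w_r-(p-1)\,e(Q)\,w_{r+1}}{[N_G(Q):Q]} .$$
*Here $Q$ runs over the conjugacy classes of elementary abelian subgroups, $|Q|=p^r$, and $e(Q)$ is the number of elementary abelian subgroups of order $p^{r+1}$ containing $Q$. The modules $\operatorname{Ind}_Q^GA(Q)$ are indecomposable, and*
$$w_r=\frac{p^{r(r-1)/2}}{n}\sum_{s=0}^{d-r}\Big(\prod_{i=1}^s\frac{p^{r+i-1}-p}{p^i-1}\Big)\sum_{j\mid k}\mu(j)\,v^{\,n/(p^{r+s}j)} .$$

The case $r=0$ of the last formula is Witt's dimension formula.

We do not obtain closed formulas for $\ell_\lambda$ or $\dim M(r,\lambda)$. These numbers involve the simple modules of symmetric groups.

**Method.** We realise both sides of Theorem A by complexes of $p$-permutation modules whose Brauer quotient at a subgroup of order $p^r$ has homology only in degree $-r$. Modules with such a resolution are determined by the Brauer characters of these homology groups. Steinberg modules and affine groups already occur in the work of Arone and Dwyer [AD] on homotopy orbits of the partition complex.

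## 2. Pure complexes

The complexes in this section are a special class of Rickard's endosplit $p$-permutation resolutions [Ri]. The arguments follow ideas of Bouc, Broué and Puig; see also [Ur, Mi]. We prove what we need.

Let $\mathcal O$ be the ring of Witt vectors of $F$, and let $G$ be a finite group. For a $p$-subgroup $Q$, put $\bar N(Q)=N_G(Q)/Q$. The Brauer quotient of an $\mathcal OG$-lattice $M$ is the $F\bar N(Q)$-module
$$M(Q)=M^Q\Big/\Big(pM^Q+\sum_{R<Q}\operatorname{Tr}_R^QM^R\Big),$$
with quotient map $\mathrm{Br}_Q$. We use Higman's criterion and the following standard facts [Th, §§11, 18, 27].

**(B1)** For a finite $G$-set $\Lambda$, one has $\mathcal O[\Lambda](Q)=F[\Lambda^Q]$. On $p$-permutation lattices, the Brauer quotient commutes with $\otimes$ and $\operatorname{Hom}_{\mathcal O}$. If $M$ is such a lattice and $Q$ is maximal with $M(Q)\neq0$, then $M(Q)$ is projective.

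**(B2)** On $M^Q$, one has $\mathrm{Br}_Q\operatorname{Tr}_Q^G=\operatorname{Tr}_1^{\bar N(Q)}\mathrm{Br}_Q$.

**(B3)** The vertices of an indecomposable lattice $M$ are the maximal $Q$ with $\operatorname{End}_{\mathcal O}(M)(Q)\ne0$.

A *complex* will mean a bounded chain complex of $p$-permutation $\mathcal OG$-lattices.

**Lemma 2.1.** *Suppose that $Z(Q)$ has homology only in degree $0$ for every $p$-subgroup $Q$. Then $Z$ is the direct sum of a contractible complex and a $p$-permutation lattice in degree $0$.*

*Proof.* We first show that a map $f:M\to N$ of $p$-permutation lattices is split injective if every $f(Q)$ is injective. After splitting off an isomorphism, we may assume that $f$ lies in the radical of the category. We must then show that $M=0$.

Otherwise, choose $Q$ maximal with $M(Q)\ne0$. Then $M(Q)$ is projective and injective. So $f(Q)$ has a retraction, and this retraction is a trace from the trivial subgroup. By (B2) it equals $g(Q)$ for some $G$-map $g:N\to M$. Now $gf$ is nilpotent modulo $p$ while $(gf)(Q)=1$, a contradiction.

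If the top non-zero degree of $Z$ is positive, its differential is therefore split injective, and we split off a contractible summand. Negative degrees are removed dually. ∎

Call a complex $X$ **pure** if, for every $r\ge0$ and every subgroup $Q$ of order $p^r$, the complex $X(Q)$ has homology only in degree $-r$. Denote this homology by $X\{Q\}$. Taking $Q=1$ shows that $X$ is split over $\mathcal O$ and that its only homology is the lattice $H_0(X)$. A **pure lattice** is a direct summand of such an $H_0(X)$.

Purity is preserved by sums, summands and restriction. It is also preserved by induction, because
$$(\operatorname{Ind}_H^GX)(Q)=\bigoplus_{gH\in(G/H)^Q}g\otimes X(g^{-1}Qg). \tag{2.1}$$

**Proposition 2.2.** *Let $X,Y$ be pure, and put $M=H_0(X)$ and $N=H_0(Y)$. Homotopy classes of chain maps $X\to Y$ correspond bijectively to $G$-maps $M\to N$. The lattice $\operatorname{Hom}_{\mathcal O}(M,N)$ is a $p$-permutation lattice, and*
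$$\operatorname{Hom}_{\mathcal O}(M,N)(Q)\cong\operatorname{Hom}_F(X\{Q\},Y\{Q\}), \tag{2.2}$$
*equivariantly and compatibly with composition.*

*Proof.* By (B1), Lemma 2.1 applies to $Z=\operatorname{Hom}_{\mathcal O}(X,Y)$. So $Z$ is the sum of $H_0(Z)=\operatorname{Hom}_{\mathcal O}(M,N)$ and a contractible complex. Now take fixed points and Brauer quotients. The isomorphism (2.2) sends a $Q$-map to the map induced by any $Q$-chain map representing it, so it respects composition. ∎

For a pure lattice $M=eH_0(X)$, with $e$ idempotent, put $M\{Q\}=\mathrm{Br}_Q(e)X\{Q\}$. This is well defined up to isomorphism, and (2.2) extends to all pure lattices.

**Proposition 2.3.**

1. *Let $M$ be an indecomposable pure lattice with vertex $Q$. Then $M\{Q\}$ is an indecomposable projective $F\bar N(Q)$-module, and the pair $(Q,M\{Q\})$ determines $M$. If $R$ is not a vertex of $M$, then $M\{R\}$ has no non-zero projective summand.*
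2. *Pure lattices $M,N$ are isomorphic if $M\{Q\}$ and $N\{Q\}$ have the same Brauer character for every $Q$.*
3. *On pure lattices, reduction modulo $p$ preserves indecomposability and vertices, and detects isomorphism.*

*Proof.* (1) The identity of $M$ is a trace from $Q$. By (B2) and (B3), $M\{Q\}$ is projective and non-zero. Every homomorphism between projective modules is a trace from the trivial subgroup. Hence, if $N$ is another indecomposable pure lattice with vertex $Q$, the map
$$\operatorname{Hom}_G(M,N)\to\operatorname{Hom}_{\bar N(Q)}(M\{Q\},N\{Q\})$$
is onto, by (B2). Taking $N=M$ shows that $M\{Q\}$ has a local endomorphism ring.

If $M\{Q\}\cong N\{Q\}$, lift a pair of inverse isomorphisms. The composite is not nilpotent modulo $p$, so it is an automorphism of $M$. Thus $M\cong N$.

If $M\{R\}$ has a non-zero projective summand, the projection onto it lifts to an element of $\operatorname{Tr}_R^G\operatorname{End}_R(M)$. This element is again an automorphism, so $M$ is relatively $R$-projective. By (B3), $R$ is a vertex.

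(2) Cancel common summands, and suppose that $M\oplus N\neq0$. Choose $Q$ of largest order among the vertices of its summands. By (1) and (B3), $M\{Q\}$ and $N\{Q\}$ are projective and not both zero. They have the same Brauer character, so they are isomorphic. By (1), $M$ and $N$ have a common summand, a contradiction.

(3) Since $\operatorname{Hom}_{\mathcal O}(M,N)$ is a $p$-permutation lattice, every $H$-map between the reductions lifts, for every $H\le G$. The assertions follow, using Higman's criterion for vertices. ∎

## 3. Proof of Theorem A

Let $\mathcal L$ be a finite lattice in the order-theoretic sense. Let $C(\mathcal L)$ have as basis in degree $j$ the chains $\hat0=x_0<\dots<x_j=\hat1$. Its differential is the alternating sum of deletions of interior terms. If a group acts on $\mathcal L$, then $C(\mathcal L)(Q)=F\otimes C(\mathcal L^Q)$. We use three standard facts; see [Wa] and, for the third, [BW].

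* If $\mathcal L$ is geometric of rank $h$, then $C(\mathcal L)$ has homology only in degree $h$, with any coefficients.
* The Euler characteristic of $C(\mathcal L)$ is the Möbius number $\mu(\mathcal L)$. It vanishes if the join of the atoms is not $\hat1$.
* If $\theta\ne\hat0,\hat1$, the chains containing no complement of $\theta$ span an acyclic subcomplex. If the complements form an antichain, the quotient by this subcomplex is
$$\bigoplus_{x\text{ a complement of }\theta}C([\hat0,x])\otimes C([x,\hat1]). \tag{3.1}$$

### The affine complex

Let $E$ be elementary abelian of rank $d$. Its affine subspaces, including $\emptyset$, form a geometric lattice $\mathrm{Aff}(E)$ of rank $d+1$. Let $K_E$ be $C(\mathrm{Aff}(E))$ with degrees lowered by $d+1$, so that $H_0(K_E)=A(E)$.

For $Q\le E$ we have $\mathrm{Aff}(E)^Q=\mathrm{Aff}(E/Q)$. Thus $K_E$ is pure as a complex for the translation group $E$, and
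$$A(E)\{Q\}=F\otimes A(E/Q). \tag{3.2}$$
Exactly $p^d-1$ affine hyperplanes miss a given point. So Weisner's formula gives the recursion $a_d=(p^d-1)a_{d-1}$ for the rank.

**Lemma 3.1.**

1. *If $1\ne g\in\mathrm{AGL}_d$ is $p$-regular, then $\mu(\mathrm{Aff}(E)^g)=0$. Hence the character of $A_d$ vanishes at $g$.*
2. *As an $\mathcal OE$-lattice, $A(E)$ is absolutely indecomposable with vertex $E$.*

*Proof.* (1) Every non-empty $g$-stable affine subspace contains a fixed point, namely the barycentre of an orbit. So the atoms of $\mathrm{Aff}(E)^g$ are the fixed points of $g$, and their join is not $E$. Now apply the Hopf trace formula.

(2) For $d\ge1$, the Hopf trace formula gives the character value $-a_{d-1}$ at each non-trivial translation. Since $a_d=(p^d-1)a_{d-1}$, we get $A(E)^E=0$. So $\sum_{x\in E}x$ annihilates $A(E)$, and $F\otimes A(E)$ has no free summand.

Apply this to $E/Q$ for each $Q<E$. By (3.2) and Proposition 2.3, no summand of $A(E)$ has vertex $Q$. As $\dim A(E)\{E\}=1$, exactly one summand has vertex $E$. The same argument applies after extending $F$. ∎

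**Lemma 3.2.** *An indecomposable pure lattice with elementary abelian vertex $Q$ has source $A(Q)$.*

*Suppose that $G$ is a $p$-group and that $M$ is pure, with $M\{Q\}=0$ unless $Q$ is elementary abelian. Then $M$ is a direct sum of the indecomposable lattices $\operatorname{Ind}_Q^GA(Q)$. Their multiplicities $b_Q$ satisfy*
$$b_Q\,[N_G(Q):Q]=\dim M\{Q\}-(p-1)\sum_{Q'}\dim M\{Q'\}, \tag{3.3}$$
*where $Q'$ runs over the elementary abelian subgroups containing $Q$ with index $p$.*

*Proof.* If $G$ is a $p$-group, then $F\bar N(Q)$ is local. So there is at most one indecomposable pure lattice with vertex $Q$. For elementary abelian $Q$ it is $\operatorname{Ind}_Q^GA(Q)$, by Lemma 3.1 and Green's indecomposability theorem. This gives the decomposition. Applied to restrictions to $Q$, it also gives the statement about sources.

By (2.1) and (3.2),
$$\dim M\{Q\}=\sum_{R\ge Q}b_R\,[N_G(R):R]\,a_{\operatorname{rank}(R/Q)},$$
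summed over all elementary abelian $R\ge Q$. If $R/Q$ has rank $j\ge1$, then $R$ contains $(p^j-1)/(p-1)$ of the subgroups $Q'$. Its contribution to the right side of (3.3) is therefore a multiple of $a_j-(p^j-1)a_{j-1}=0$. ∎

### The partition complex

Let $\Pi_n$ be the lattice of set partitions of an $n$-set, and $\mathcal B_n$ the lattice of its subsets. They are geometric, of ranks $n-1$ and $n$. The homology of $C(\mathcal B_n)$ is the sign module. There is a classical isomorphism
$$\mathrm{Lie}(n)\cong\mathrm{sgn}\otimes H_{n-1}(C(\Pi_n))^*,$$
valid over $\mathbb Z$ [Ro]. Let $\Xi_n$ be $\operatorname{Hom}_{\mathcal O}(C(\Pi_n),C(\mathcal B_n))$ with degrees lowered by one. Then $H_0(\Xi_n)=\mathrm{Lie}_{\mathcal O}(n)$.

For $n=p^rm$, let $E_r$ act on $E_r\times\{1,\dots,m\}$. Its normaliser consists of the maps $(x,i)\mapsto(ax+f_i,\sigma i)$, with $a\in\mathrm{GL}_r$, $f\in E_r^m$ and $\sigma\in S_m$. Thus
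$$W_r:=\bar N(E_r)=(E_r^m/E_r)\rtimes(\mathrm{GL}_r\times S_m).$$

The fixed-point calculation in the next proof is known [ADL, Proposition 6.2; AB, Corollary 6.8]. We include it to keep track of the normaliser action.

**Proposition 3.3.** *The complex $\Xi_n$ is pure. We have $\Xi_n\{Q\}=0$ unless $Q$ is conjugate to some $E_r$, and*
$$\Xi_n\{E_r\}\cong\operatorname{Ind}_{\mathrm{GL}_r\times S_m}^{W_r}(\mathrm{St}_r\boxtimes\mathrm{Lie}_F(m)). \tag{3.4}$$

*Proof.* The case $Q=1$ is clear. Let $Q\neq1$ have $m$ orbits, and let $\theta\in\Pi_n^Q$ be the partition into orbits. An invariant partition $x$ is a complement of $\theta$ exactly when $Q$ permutes its blocks transitively and each block meets each orbit once. The complements therefore form an antichain. So (3.1) computes the homology of $C(\Pi_n^Q)$, equivariantly for the normaliser of $Q$. This is trivially true also when $\theta=\hat1$.

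The stabiliser $R\le Q$ of a block of $x$ fixes that block pointwise. Hence $[\hat0,x]\cong\Pi_m$, and $[x,\hat1]$ is the lattice of subgroups between $R$ and $Q$.

If $R$ does not contain the Frattini subgroup $\Phi(Q)$, then $R\Phi(Q)$ is an interior element of this lattice with no complement. Then $C([x,\hat1])$ is acyclic. If $R\ge\Phi(Q)$, then $R$ is normal and fixes every block pointwise. So $R=1$, and $Q$ is elementary abelian and semiregular.

For $Q=E_r$, the group $W_r$ permutes the complements transitively, with stabiliser $\mathrm{GL}_r\times S_m$. The homology of $C(\Pi_n^Q)$ thus lies in degree $m-1+r$ and is induced from $\mathrm{St}_r\boxtimes H_{m-1}(C(\Pi_m))$. The homology of $C(\mathcal B_n^Q)=C(\mathcal B_m)$ is the sign module of $S_m$, in degree $m$. So $\Xi_n(Q)$ has homology only in degree $m-(m-1+r)-1=-r$. Since $\mathrm{St}_r$ is self-dual over $F$, we obtain (3.4). ∎

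### The comparison

*Proof of Theorem A.* It suffices to work over $\mathcal O=\mathbb Z_p$, because $\mathbb Z_{(p)}G$-lattices with isomorphic completions are isomorphic. Write $I(n)$ for the right side of the theorem. Put $H=\mathrm{AGL}_d\times S_k$, let $E$ be its translation subgroup, and set
$$Y=(\mathrm{St}_d\otimes K_E)\boxtimes\mathrm{Lie}(k).$$

The lattice $\mathrm{St}_d\boxtimes\mathrm{Lie}(k)$ is projective for $H/E$. It is therefore a $p$-permutation lattice for $H$, and its Brauer quotient at $Q$ vanishes unless $Q\le E$. Hence $Y$ is pure. By (2.1), $I(n)=H_0(\operatorname{Ind}_H^{S_n}Y)$ is pure, and $I(n)\{Q\}=0$ unless $Q$ is conjugate to some $E_r$. By Proposition 2.3(2), it remains to compare Brauer characters at each $E_r$.

*The case $r=0$.* By Lemma 3.1(1), the character of $\mathrm{St}_d\otimes A_d$ vanishes on non-trivial $p$-regular elements. Its degree is $|\mathrm{GL}_d|$. So on $p$-regular elements it equals $p^{-d}$ times the regular character of $\mathrm{AGL}_d$.

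Let $\zeta$ be a faithful linear character of $C_n$. Klyachko's formula for $\mathrm{Lie}(k)$ shows that $I(n)$ has Brauer character $p^{-d}\operatorname{Ind}_{C_k}^{S_n}(\zeta|_{C_k})$. On $p$-regular elements of $C_n$ we have $\zeta=p^{-d}\operatorname{Ind}_{C_k}^{C_n}(\zeta|_{C_k})$. So this is also the Brauer character of $\mathrm{Lie}(n)$. This argument applies for every $n$.

*General $r$.* Write $E=E_r\oplus\mathbb F_p^{d-r}$ and $m=n/p^r$. Let $\mathcal P\le\mathrm{GL}_d$ be the stabiliser of $E_r$, so that $N_H(E_r)=(E\rtimes\mathcal P)\times S_k$.

The group $H$ is transitive on the subgroups of $E$ of order $p^r$. Hence the cosets contributing to (2.1) form a single $N_{S_n}(E_r)$-orbit, and
$$I(n)\{E_r\}\cong\operatorname{Ind}_{N_H(E_r)}^{N_{S_n}(E_r)}\big((\mathrm{St}_d\otimes A(E/E_r))\boxtimes\mathrm{Lie}_F(k)\big).$$

The restriction of the Steinberg character to $\mathcal P$ is induced from the Steinberg character of the Levi subgroup $\mathrm{GL}_r\times\mathrm{GL}_{d-r}$ [Ca, Proposition 6.3.3]. By the projection formula, $I(n)\{E_r\}$ has the Brauer character of
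$$\operatorname{Ind}_{\mathrm{GL}_r\times\mathrm{AGL}_{d-r}\times S_k}^{W_r}\big(\mathrm{St}_r\boxtimes(\mathrm{St}_{d-r}\otimes A_{d-r})\boxtimes\mathrm{Lie}(k)\big)
=\operatorname{Ind}_{\mathrm{GL}_r\times S_m}^{W_r}(\mathrm{St}_r\boxtimes I(m)).$$
By the case $r=0$ in degree $m$, this is the Brauer character of (3.4). ∎

## 4. The indecomposable summands

For $n=p^rm$ and an $FS_m$-module $N$, put
$$J_r(N)=\operatorname{Ind}_{\mathrm{GL}_r\times S_m}^{W_r}(\mathrm{St}_r\boxtimes N).$$
Its coinvariants under the normal $p$-subgroup $E_r^m/E_r$ are $\mathrm{St}_r\boxtimes N$. Taking these coinvariants preserves projectivity and kills no non-zero module. Also, $\mathrm{St}_r$ is absolutely simple and projective over $F$. It follows that:

* $J_r$ preserves indecomposability and distinguishes isomorphism classes;
* $J_r(N)$ is projective exactly when $N$ is projective.

**Lemma 4.1.** *The module $\mathrm{Lie}(p^r)\circ P^\lambda$ is the reduction of a pure lattice $M$ such that $M\{E_r\}\cong J_r(P^\lambda)$. If $|Q|\ge p^r$ and $Q$ is not conjugate to $E_r$, then $M\{Q\}=0$.*

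*Proof.* Put $q=p^r$, and lift $P^\lambda$ to a projective lattice $P$. The $S_m\wr S_q$-lattice $P^{\otimes q}$ is a summand of the permutation lattice $(\mathcal OS_m)^{\otimes q}$, which is free over the base group. Its Brauer quotient therefore vanishes at every subgroup that meets the base group non-trivially.

By Proposition 3.3, $P^{\otimes q}\otimes\Xi_q$ is pure. Its Brauer quotient at $Q$ is acyclic unless $Q$ is elementary abelian and permutes the $q$ blocks semiregularly. Inducing to $S_n$ gives $M$ and the vanishing statement.

For $Q=E_r$, the cosets contributing to (2.1) are the partitions into $q$ blocks permuted regularly by $Q$. These are the complements in the proof of Proposition 3.3. They form one $W_r$-orbit, with stabiliser $\mathrm{GL}_r\times S_m$.

We have $\Xi_q\{E_r\}=\mathrm{St}_r$. The module $P^{\otimes q}(E_r)$ has basis $x^{\otimes q}$, for $x$ in a basis of $P$. It is a Frobenius twist of $P^\lambda$, with trivial $\mathrm{GL}_r$-action. Since $P^\lambda$ is defined over $\mathbb F_p$, this twist is isomorphic to $P^\lambda$. ∎

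*Proof of Theorem B.* By Lemma 4.1 and Proposition 2.3, $M(r,\lambda)$ exists and is unique. It is the reduction of the indecomposable pure lattice determined by the pair $(E_r,J_r(P^\lambda))$. These pairs are distinct, and Lemma 3.2 gives the source.

By Propositions 2.3 and 3.3, every indecomposable summand of $\mathrm{Lie}(n)$ has some $E_r$ as a vertex. The summands with vertex $E_r$ correspond, with multiplicities, to the indecomposable projective summands of $J_r(\mathrm{Lie}_F(m))$. These are the modules $J_r(P^\lambda)$, each occurring $\ell_\lambda$ times. This proves the decomposition. The endo-$p$-permutation property is part of Proposition 2.2.

Finally, all summands of the pure $\mathrm{AGL}_d$-lattice $\mathrm{St}_d\otimes A_d$ have vertices in $E$. Its restriction to $E$ is a multiple of $A_d$, so all these vertices equal $E$. Since $(\mathrm{St}_d\otimes A_d)\{E\}=\mathrm{St}_d$, the lattice is indecomposable. As $N_{S_{p^d}}(E)=\mathrm{AGL}_d$, Theorem A identifies the Green correspondent of its reduction with $M(d,(1))$. ∎

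**Corollary 4.2.** *For $d\ge1$, the module $\mathrm{Lie}^{\rm pf}(p^d)$ is indecomposable if and only if $d=1$ or $p^d\in\{4,8,9\}$.*

*Proof.* The listed cases are known [ES, BDEM]. By Theorem B, the module is decomposable as soon as $\mathrm{Lie}^{\max}(p^j)\ne0$ for some $0<j<d$. This non-vanishing holds for $p^j=8$, for $p^j=9$, and for $p^j=p\ge5$. Indeed, the projective-free parts in those degrees have dimensions $816$, $1683$ and $p-1$ [ES, BDEM]. ∎

The next result extends the dimension formula of [ET] from $d=1$ to all $d$.

**Corollary 4.3.** *Let $n=pm$. Let $P\le S_n$ be a $p$-subgroup containing exactly $t$ fixed-point-free elements of order $p$. The projective-free part of $\operatorname{Res}_P\mathrm{Lie}_F(n)$ has dimension $t\,p^{m-1}(m-1)!$.*

*Proof.* Apply (3.3) with $Q=1$, and use (3.4) with $r=1$. ∎

For Sylow 2-subgroups of $S_6$ and $S_8$, this gives $3\cdot8=24$ and $17\cdot48=816$. These equal the known dimensions of $\mathrm{Lie}^{\rm pf}(6)$ and $\mathrm{Lie}^{\rm pf}(8)$.

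## 5. Proof of Theorem C

We may assume that $F$ is algebraically closed. Put $G=S_n$ and $E=E_d$. Let $U_n$ denote $FS_n$ for part (1), and $V^{\otimes n}$ with the place permutation action for part (2).

For an $FL$-module $M$, let $\rho_L(M)$ be the rank of the norm element $\sum_{g\in L}g$ on $M$. Let $\mathrm{ss}_L M$ be the direct sum of the composition factors of $M$. The free part of an $FE$-module $M$ has dimension $|E|\rho_E(M)$.

**Lemma 5.1.** *The number $\delta_n=1-|E|\,\rho_E(\mathrm{ss}_GU_n)/\dim U_n$ is $O(c^n)$ for some $c<1$.*

*Proof.* Passing to an associated graded module cannot increase the rank of an operator. It therefore suffices to prove the bound for $\mathrm{ss}_LU_n$, for some $L$ with $E\le L\le G$.

Fix $q=p^3$. Put $N=\lfloor n/q\rfloor$ and $\Sigma=\mathrm{ss}_{S_q}U_q$. The module $\Sigma$ contains the trivial module and the faithful simple module $D^{(q-1,1)}$. Some tensor power $\Sigma^{\otimes t}$ therefore has a non-zero projective summand [Al, §7, Theorem 1]. Let $\eta>0$ be the proportion of the dimension that this summand occupies. Then the projective-free part of $\Sigma^{\otimes N}$ has proportion at most $(1-\eta)^{\lfloor N/t\rfloor}$.

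Suppose that $|E|\le q$. Take $L=S_q^N\times S_{n-qN}$, with $E$ acting in the same way on each of the $N$ blocks. Then $\mathrm{ss}_LU_n$ is the outer tensor product of $\Sigma^{\boxtimes N}$ with another module. Hence $\delta_n\le(1-\eta)^{\lfloor N/t\rfloor}$.

Suppose that $|E|>q$. Write $E=E'\times E''$ with $|E'|=q$, and take $L=S_q^N\rtimes E''$. Here $E'$ lies diagonally in $S_q^N$, and $E''$ permutes the factors semiregularly. By Clifford's theorem, the restriction of $\mathrm{ss}_LU_n$ to $S_q^N$ is semisimple, so it is a multiple of $\Sigma^{\boxtimes N}$. Its isotypic components are indexed by $N$-tuples of simple modules and are permuted by $E''$.

The sum of the components in regular $E''$-orbits is, as an $E$-module, induced from $E'$. Its free parts for $E$ and for $E'$ therefore have the same dimension.

Let $\vartheta<1$ be the largest proportion of $\Sigma$ occupied by one isotypic component. A non-trivial element of $E''$ has $N/p$ cycles on the factors. So the tuples it fixes account for a proportion at most $\vartheta^{N-N/p}$. Altogether,
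$$\delta_n\le(1-\eta)^{\lfloor N/t\rfloor}+n\,\vartheta^{N/2}.\qquad∎$$

*Proof of Theorem C.* If $M$ is projective-free and $D$ is simple, then $\rho_G(M\otimes D^*)=0$. Indeed, a non-zero norm is a map $D\to M$ that factors through the injective hull of $D$, and this would embed the hull in $M$. If $M$ is projective, then $\rho_G(M\otimes-)$ is additive on exact sequences. So, for every $M$,
$$\rho_G(M^{\rm pf}\otimes U_n)=\rho_G(M\otimes U_n)-\rho_G(M\otimes\mathrm{ss}_GU_n).$$

The module $\mathrm{St}_d\boxtimes\mathrm{Lie}(k)$ is a summand of $F[\mathrm{GL}_d\times S_k]$. By Theorem A, $\mathrm{Lie}_F(n)$ is therefore a summand of $\operatorname{Ind}_E^GA_d$. Since $\rho_G\circ\operatorname{Ind}_E^G=\rho_E$, we obtain
$$\rho_G(\mathrm{Lie}^{\rm pf}(n)\otimes U_n)\le\rho_E(A_d\otimes U_n)-\rho_E(A_d\otimes\mathrm{ss}_GU_n)\le a_d\,\delta_n\dim U_n. \tag{5.1}$$
The last inequality uses that $A_d\otimes FE$ is free of rank $a_d$.

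Now $a_d\le p^{d(d+1)/2}=e^{O(\log^2n)}$. For $U_n=FS_n$, the left side of (5.1) is $\dim\mathrm{Lie}^{\rm pf}(n)$. So Lemma 5.1 gives (1).

For (2), let $\mathcal N(M)$ be the image of the norm on $M\otimes V^{\otimes n}$. This is additive in $M$ and natural in $V$. The norm identifies $V^{\otimes n}$, the coinvariants of $FS_n\otimes V^{\otimes n}$, with $\mathcal N(FS_n)$. Under this identification, $\mathcal N(\mathrm{Lie}(n))=L^n(V)$.

Put $B^n(V)=\mathcal N(\mathrm{Lie}^{\max}(n))$. It is a natural summand of $L^n(V)$, and also of $V^{\otimes n}$ because $\mathrm{Lie}^{\max}(n)$ is injective. Its codimension in $L^n(V)$ is the left side of (5.1). Since $\dim L^n(V)\sim(\dim V)^n/n$, part (2) follows. ∎

## 6. Proof of Theorem D

Let $F=\mathbb F_p$, and make $T(V)$ a Hopf algebra with $V$ primitive. Natural endomorphisms of $T$ preserve degree and act by linear combinations of place permutations [LLW, (2.2)]. Over $\mathbb Z_p$ we consider endomorphisms of the same form. The multilinear part $T(m)$ is the regular $S_m$-module, and its primitive elements form $\mathrm{Lie}(m)$.

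We use two constructions from [SW].

* If $f$ is a natural coalgebra endomorphism, then $f^{N!}$ converges in each degree to an idempotent natural coalgebra endomorphism $f^\infty$.
* An $S_m$-map $\varphi:T(m)\to\mathrm{Lie}(m)$ defines a natural map $V^{\otimes m}\to L^m(V)$. Its James–Hopf extension is
$$f_\varphi(x_1\cdots x_i)=\sum\varphi(x_{I_1})\cdots\varphi(x_{I_j}).$$
The sum is over partitions of $\{1,\dots,i\}$ into blocks of size $m$, ordered by least element, and $x_I$ is the subword on $I$. The values of $\varphi$ are primitive, so $f_\varphi$ is a coalgebra map. It vanishes in degrees $0<i<m$ and equals $\varphi$ in degree $m$.

**Lemma 6.1.** *Let $e$ be an idempotent natural coalgebra endomorphism. If $e\,\mathrm{Lie}(m)\ne0$, then $e\,\mathrm{Lie}(pm)\neq0$.*

*Proof.* We first lift $e$ to $\mathbb Z_p$. Suppose that a coalgebra map $f$ over $\mathbb Z_p$ reduces to $e$ in degrees less than $i$. In degree $i$, the difference $e-f$ modulo $p$ takes primitive values. Since $T(i)$ is free, this difference lifts to some $\varphi:T(i)\to\mathrm{Lie}_{\mathbb Z_p}(i)$. The convolution $f*f_\varphi$ agrees with $f$ below degree $i$ and lifts $e$ through degree $i$. By induction we obtain a lift $f$, and then an idempotent lift $\tilde e=f^\infty$.

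Over $\mathbb Q_p$, the coradical filtration of $T(V)$ has associated graded coalgebra $\operatorname{Sym}L(V)$. On it, $\tilde e$ induces $\operatorname{Sym}(\tilde e|_{L(V)})$. Write Frobenius characteristics in terms of power sums $t_1,t_2,\dots$, and put $\xi=\sum_{i\ge1}\operatorname{ch}(\tilde e\,\mathrm{Lie}(i))$. Then
$$\sum_{i\ge0}\operatorname{ch}(\tilde e\,T(i))=\exp\sum_{j\ge1}\frac1j\,\xi(t_j,t_{2j},\dots).$$

The lattices $\tilde e\,T(i)$ are projective, so the left side does not involve $t_p$. Set every $t_j$ other than $t_p$ equal to zero, take logarithms, and compare coefficients of $t_p^m$. This shows that an element of cycle type $(p^m)$ has trace
$$-p^{m-1}\dim e\,\mathrm{Lie}(m)\neq0$$
on $\tilde e\,\mathrm{Lie}(pm)$. ∎

*Proof of Theorem D.* Fix $n$. Let $\mathcal R$ be the set of endomorphisms of $\bigoplus_{i\le n}\mathrm{Lie}(i)$ induced by natural coalgebra endomorphisms of $T$. Convolution induces addition on primitives, so $\mathcal R$ is a finite $\mathbb F_p$-algebra. Every idempotent of $\mathcal R$ is induced by an idempotent coalgebra map, obtained as $f^\infty$.

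Let $\varepsilon\in\mathcal R$ be a primitive idempotent, induced by the idempotent $e$. Let $m$ be the least positive degree in which $e\ne0$. Then $eT(m)$ consists of primitives. So $\varepsilon\,\mathrm{Lie}(m)=eT(m)$ is projective and non-zero.

Let $P$ be any non-zero projective summand of $\varepsilon\,\mathrm{Lie}(i)$, with $i\le n$. Choose a projection $\varphi:T(i)\to P$. The element $\varepsilon f_\varphi\varepsilon$ is the identity on $P$. It is not nilpotent, so it is a unit of the local ring $\varepsilon\mathcal R\varepsilon$. But it vanishes below degree $i$ and has image $P$ in degree $i$. Hence $i=m$ and $P=\varepsilon\,\mathrm{Lie}(m)$.

Thus $\varepsilon\,\mathrm{Lie}(m)\cong P^\lambda$ for some $\lambda$, which we call the *type* of $\varepsilon$. No other $\varepsilon\,\mathrm{Lie}(i)$ has a non-zero projective summand.

The map $f_\varphi$ factors, as a coalgebra map, through the tensor Hopf algebra on $\varphi(V^{\otimes m})$. The multilinear primitives of that algebra in degree $jm$ form $\mathrm{Lie}(j)\circ P^\lambda$. Since $\varepsilon f_\varphi\varepsilon$ is a unit,
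$$\varepsilon\,\mathrm{Lie}(n)\text{ is a summand of }\mathrm{Lie}(p^r)\circ P^\lambda\quad\text{if }n=p^rm. \tag{6.1}$$

Now write $1=\sum_\alpha\varepsilon_\alpha$ as a sum of orthogonal primitive idempotents. Exactly $\ell_\lambda$ of them have type $\lambda$, for each $\lambda$ with $|\lambda|\le n$. By Lemma 6.1, $\varepsilon_\alpha\mathrm{Lie}(n)\ne0$ whenever the type $\lambda$ satisfies $n=p^r|\lambda|$ for some $r$. The number of such $\alpha$ is
$$\sum_r\sum_{\lambda\vdash n/p^r}\ell_\lambda .$$
By Theorem B, this is the total number of indecomposable summands of $\mathrm{Lie}(n)$. So each of these modules $\varepsilon_\alpha\mathrm{Lie}(n)$ is indecomposable, and all the others vanish.

By (6.1) and Lemma 4.1, the vertex of such an $\varepsilon_\alpha\mathrm{Lie}(n)$ has order at most $p^r$. By Theorem B, the product of these upper bounds equals the product of the orders of the vertices. So every bound is attained, and $\varepsilon_\alpha\mathrm{Lie}(n)\cong M(r,\lambda)$.

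For a given retract $\mathcal A$, choose the decomposition of $1$ to refine the idempotent of $\mathcal A$. This gives the formula for $\operatorname{Prim}_n\mathcal A$.

Finally, let $e$ have image $\mathcal A^{\min}$. Its idempotent in $\mathcal R$ has a primitive summand of type $(1)$, induced by some $f$. The image of $(efe)^\infty$ is a retract that contains $V$ and lies in $\mathcal A^{\min}$. By minimality it equals $\mathcal A^{\min}$. So the idempotent of $\mathcal A^{\min}$ is primitive of type $(1)$, and $\operatorname{Prim}_{p^d}\mathcal A^{\min}\cong M(d,(1))$. ∎

## 7. Proof of Theorem E

Write $X/U$ for the coinvariants of a module or complex under a group $U$.

**Lemma 7.1.** *Let $E$ be elementary abelian, let $U\le E$, and let $X$ be a pure complex for $E$. Then $X/U$ is pure for $E/U$. The natural map $H_0(X)/U\to H_0(X/U)$ is onto, with torsion kernel.*

*Proof.* By induction we may assume that $|U|=p$. By Proposition 2.2 and Lemma 3.2, $X$ is homotopy equivalent to a sum of complexes $\operatorname{Ind}_{E'}^EK_{E'}$.

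If $E=U$, these complexes are $\mathcal OU$ in degree $0$ and the augmentation complex $\mathcal OU\to\mathcal O$. Their coinvariants are $\mathcal O$ and a contractible complex, so the lemma holds. Restricting to $U$ proves the assertion about $H_0$ in general.

It remains to prove purity for $X=\operatorname{Ind}_{E'}^EK_{E'}$. If $U\not\le E'$, then $X/U=\operatorname{Ind}_{E'}^{E/U}K_{E'}$, which is pure. If $U\le E'$, then $X/U$ is induced from $K_{E'}/U$. So we may assume that $X=K_E$.

Let $U\le Q\le E$ with $|Q/U|=p^r$. A $U$-orbit of chains is fixed by $Q$ exactly when its chains are fixed by one of the $p^r$ complements $R$ of $U$ in $Q$. A chain fixed by two different complements is fixed by $Q$. This gives an exact sequence of complexes
$$0\to X(Q)^{\oplus(p^r-1)}\to\bigoplus_RX(R)/U\to(X/U)(Q/U)\to0 .$$

The left term has homology only in degree $-r-1$. The complex $X(R)$ is $F\otimes K_{E/R}$ with degrees lowered by $r$. By the case $E=U$, the middle term therefore has homology only in degree $-r$. By the long exact sequence, so does the right term. ∎

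*Proof of Theorem E(1).* Lie powers commute with reduction modulo $p$ and preserve retracts. So it suffices to treat $V=\mathcal O[\Lambda]$, where $\Lambda$ is a free $G$-set of size $v$.

Let $\zeta$ be a faithful linear character of $C_k$. Then $\mathrm{Lie}_{\mathcal O}(k)\cong\operatorname{Ind}_{C_k}^{S_k}\zeta$, since both sides are projective with the same character. Put $E=\mathbb F_p^d$ and $\Gamma=\mathrm{GL}_d\times C_k$. Index the tensor positions by $E\times C_k$, and form the $(G\times\Gamma)$-complex
$$\mathcal Y=(K_E\otimes V^{\otimes n})/E .$$

The stabiliser in $G\times E$ of a word in $\Lambda^n$ meets $G$ trivially. It is therefore the graph of a homomorphism $\psi:U\to G$, for some $U\le E$. The orbit of this word contributes
$$\operatorname{Ind}_{\psi(U)}^G(K_E/\ker\psi)$$
to $\mathcal Y$. By Lemma 7.1, $\mathcal Y$ is pure for $G$, and $H_0(\mathcal Y)$ is the torsion-free quotient of $(A_d\otimes V^{\otimes n})/E$. Also, $\mathcal Y\{Q\}=0$ unless $Q$ is elementary abelian.

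Since $\mathrm{St}_d\boxtimes\zeta$ is a summand of $\mathcal O\Gamma$, the complex $\mathcal X=((\mathrm{St}_d\boxtimes\zeta)\otimes\mathcal Y)/\Gamma$ is a summand of $\mathcal Y$. By Theorem A, $H_0(\mathcal X)$ is the torsion-free quotient of $(\mathrm{Lie}(n)\otimes V^{\otimes n})/S_n$. This quotient is $L^n(V)$, because the evaluation map onto $L^n(V)$ is an isomorphism after inverting $p$.

So $L^n(V)$ is pure, and its summands have elementary abelian vertices. Lemma 3.2 gives their sources. By Proposition 2.3, there are only finitely many indecomposable pure $\mathcal OG$-lattices, and they stay indecomposable modulo $p$. ∎

*Proof of Theorem E(2).* By (3.3), it suffices to show that $\dim L^n(V)\{Q\}=w_r$ for $Q$ elementary abelian of order $p^r$.

Let $B$ be the basis of $K_E\otimes V^{\otimes n}$ consisting of pairs (chain, word). All counts below are signed by homological degree. Taking the Euler characteristic of $\mathcal X(Q)$ gives
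$$\dim L^n(V)\{Q\}=\frac{(-1)^r}{|\Gamma|}\sum_{\substack{t=(a,c)\in\Gamma\\ t\ p\text{-regular}}}\mathrm{St}_d(a)\,\zeta(c)\,\big|(B/E)^{Q\times\langle t\rangle}\big| . \tag{7.1}$$
By Glauberman's lemma on coprime actions, $(B/E)^t=B^t/E^a$ as $Q$-sets.

Put $f(s)=\prod_{i=0}^{s-1}(p-p^{r+i})$. We claim that
$$\big|(B^t/E^a)^Q\big|=\frac1{|E^a|}\sum_\Delta f\big(\operatorname{rank}(\Delta\cap E)\big)\,\big|(B^t)^\Delta\big|, \tag{7.2}$$
where $\Delta$ runs over the subgroups of $Q\times E^a$ that project onto $Q$.

To prove this, consider a point of $B^t$. It contributes to either side only if its stabiliser projects onto $Q$. Suppose it does, and let the stabiliser meet $E$ in rank $s$. The point has weight $p^s/|E^a|$ on the left. Its stabiliser contains $\binom sj_p\,p^{r(s-j)}$ subgroups $\Delta$ with $\operatorname{rank}(\Delta\cap E)=j$. So (7.2) follows from the $q$-binomial identity
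$$x^s=\sum_{j=0}^s\binom sj_q\,y^{s-j}\prod_{i=0}^{j-1}(x-q^iy),$$
taken with $x=q=p$ and $y=p^r$.

Let $U\le E^a$ be the second projection of $\Delta$. The signed count $|(B^t)^\Delta|$ has the factor $\mu(\mathrm{Aff}(E/U)^a)$. If $a\ne1$, then $a$ acts non-trivially on $E/U$, because it is $p$-regular and centralises $U$. The factor then vanishes by Lemma 3.1(1). So only $a=1$ contributes to (7.1).

Let $a=1$, and let $c$ have order $j$. Fixed words exist only if $\Delta$ is the graph of a surjection $U\to Q$. If $U$ has rank $r+s$, then
$$\big|(B^t)^\Delta\big|=(-1)^{r+s}\,a_{d-r-s}\,v^{\,n/(p^{r+s}j)}.$$
The number of such graphs is
$$\binom d{r+s}_p\ \prod_{i=0}^{r-1}(p^{r+s}-p^i)=\frac{p^{r(r-1)/2}\,a_d}{a_s\,a_{d-r-s}} .$$

Finally, $\mathrm{St}_d(1)/(|\Gamma|\,|E|)=1/(a_dn)$, and the sum of $\zeta(c)$ over the elements of order $j$ is $\mu(j)$. Substituting into (7.1) gives
$$\dim L^n(V)\{Q\}=\frac{p^{r(r-1)/2}}n\sum_{s=0}^{d-r}\frac{(-1)^sf(s)}{a_s}\sum_{j\mid k}\mu(j)\,v^{\,n/(p^{r+s}j)}=w_r .\qquad∎$$

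**Example.** Let $V$ be the regular module of the Klein four group, with $p=2$. The same five indecomposables suffice in every degree, which explains the observation of [KS]. For $n=8$ we have $(w_0,w_1,w_2)=(8160,32,6)$. So $L^8(V)$ consists of $2016$ copies of the regular module, $13$ copies of each of the three two-dimensional transitive permutation modules, and $6$ copies of $A_2$.

## References

[AB] G. Arone, L. Brantner, *The action of Young subgroups on the partition complex*, arXiv:1801.01491.

[AD] G. Arone, W. Dwyer, *Partition complexes, Tits buildings and symmetric products*, Proc. London Math. Soc. 82 (2001).

[ADL] G. Arone, W. Dwyer, K. Lesh, *Bredon homology of partition complexes*, arXiv:1306.0056.

[Al] J. L. Alperin, *Local Representation Theory*, Cambridge University Press, 1986.

[BDEM] R. M. Bryant, S. Danz, K. Erdmann, J. Müller, *Vertices of Lie modules*, arXiv:1309.2085.

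[BLT] R. M. Bryant, K. J. Lim, K. M. Tan, *Asymptotic behaviour of Lie powers and Lie modules*, arXiv:1009.0974.

[BM] R. M. Bryant, I. C. Michos, *Lie powers of free modules for certain groups of prime power order*, J. Austral. Math. Soc. 71 (2001), 149–158.

[BSc] R. M. Bryant, M. Schocker, *The decomposition of Lie powers*, Proc. London Math. Soc. 93 (2006).

[BSt] R. M. Bryant, R. Stöhr, *On the module structure of free Lie algebras*, Trans. Amer. Math. Soc. 352 (2000).

[BW] A. Björner, J. W. Walker, *A homotopy complementation formula for partially ordered sets*, European J. Combin. 4 (1983).

[Ca] R. W. Carter, *Finite Groups of Lie Type*, Wiley, 1985.

[CHN] F. Cohen, D. Hemmer, D. Nakano, *The Lie module and its complexity*, arXiv:1503.01545.

[ELT] K. Erdmann, K. J. Lim, K. M. Tan, *The complexity of the Lie module*, arXiv:1108.3128.

[ES] K. Erdmann, M. Schocker, *Modular Lie powers and the Solomon descent algebra*, arXiv:math/0408211.

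[ET] K. Erdmann, K. M. Tan, *The Lie module of the symmetric group*, arXiv:0906.5390.

[Kl] A. A. Klyachko, *Lie elements in the tensor algebra*, Siberian Math. J. 15 (1974).

[KS] L. G. Kovács, R. Stöhr, *On Lie powers of regular modules in characteristic 2*, Rend. Sem. Mat. Univ. Padova 112 (2004), 41–69.

[LLW] J. Li, F. Lei, J. Wu, *Module structure on Lie powers and natural coalgebra-split sub Hopf algebras of tensor algebras*, arXiv:1002.0434.

[Lu] G. Lusztig, *The Discrete Series of $GL_n$ over a Finite Field*, Ann. of Math. Studies 81, 1974.

[Mi] S. K. Miller, *On endosplit $p$-permutation resolutions and Broué's conjecture for $p$-solvable groups*, arXiv:2408.04094.

[Ri] J. Rickard, *Splendid equivalences: derived categories and permutation modules*, Proc. London Math. Soc. 72 (1996).

[Ro] A. Robinson, *Partition complexes, duality and integral tree representations*, Algebr. Geom. Topol. 4 (2004).

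[SW] P. Selick, J. Wu, *On natural coalgebra decompositions of tensor algebras and loop suspensions*, Mem. Amer. Math. Soc. 148 (2000), no. 701.

[Th] J. Thévenaz, *$G$-Algebras and Modular Representation Theory*, Oxford University Press, 1995.

[Ur] J.-M. Urfer, *Endo-$p$-permutation modules*, J. Algebra 316 (2007).

[Wa] M. L. Wachs, *Poset topology: tools and applications*, in Geometric Combinatorics, IAS/Park City Math. Ser. 13, 2007.
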